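\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fr}{\mathfrak r}
\newcommand{\uX}{\underline X}
\newcommand{\uY}{\underline Y}
\newcommand{\uZ}{\underline Z}
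\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Realizations and singular spectrum]{Realizations of Non-Commutative Rational Functions and Absolute Continuity in Free Probability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-constant self-adjoint non-commutative (nc) polynomial or rational function in operators with finite free Fisher information has an absolutely continuous distribution. For a polynomial of degree $m$, the density is locally in $L^3$ outside a finite set, and the distribution function is H\"older continuous with exponent $2/(3m)$; both exponents are optimal. For bounded freely independent operators with arbitrary distributions, we show that a polynomial has no singular continuous spectrum unless it is isospectral to a polynomial in one of the variables. The proofs use realizations. A minimal realization of a bounded function is shown to be square integrable, and almost every point of the singular spectrum is then shown to be a critical value of a finite dimensional eigenvalue problem for the pencil.
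\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Non-commutative (nc) polynomials and rational functions enter free probability through their values on a tuple $\uX=(X_1,\ldots,X_d)$ of self-adjoint operators in a tracial von Neumann algebra. The distributions of these values describe the limiting spectra of many random matrix models, and a basic question is whether they have densities. In classical probability, a non-constant polynomial in a random vector with a density again has a density. In the nc setting there is no joint density, and the standard substitute for a smooth one is the finiteness of Voiculescu's free Fisher information \cite{Voi}. The following is known under this assumption.

\begin{introthm}[\cite{CS,MSW,MSY,BM}]\label{thm:known}
Suppose that $\uX$ has finite free Fisher information. The distribution of a non-constant self-adjoint nc rational function in $\uX$ has no atoms. For a polynomial of degree $m\ge1$, the distribution function is H\"older continuous with exponent $\frac{2}{3(2^m-1)}$.
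\end{introthm}

Atoms were excluded for polynomials by Charlesworth--Shlyakhtenko \cite{CS} and Mai--Speicher--Weber \cite{MSW}, and for rational functions by Mai--Speicher--Yin \cite{MSY}. The exponent is due to Banna--Mai \cite{BM}. Theorem \ref{thm:known} does \textbf{not} exclude a singular continuous part. Under stronger assumptions, it is shown in \cite{CS} that the distribution of a non-constant polynomial is not purely singular. These works leave the problem of absolute continuity open.

The same problem arises when $X_1,\ldots,X_d$ are \textbf{freely independent} with arbitrary distributions. The atoms are well understood in this case \cite{SS,BBL,ACSY}. A singular continuous part was ruled out for the sum of two non-scalar variables by Belinschi \cite{Bel}, and for the product of positive ones by Ji \cite{Ji}. For general polynomials it is ruled out when the variables have algebraic Cauchy transforms, since algebraicity is preserved \cite{SS,And}. To our knowledge, the case of general polynomials has been open even for variables with absolutely continuous distributions.

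We solve both problems by means of realizations. Porat and Vinnikov \cite[Lemma 3.4, Theorems 3.5 and 4.7]{PV} showed that the difference-differential operators recover the resolvent of a minimal pencil from the function, and deduced that the pencil is invertible wherever the function is regular. We carry this idea over to operators, with the trace in place of the evaluation at a centre. It shows that the state vectors of a minimal realization of a bounded function are square integrable, and so can be decomposed along the spectrum. A second use of the same operators shows that, on the singular spectrum, the resulting generalized eigenvectors are critical points of an eigenvalue problem.

Several other ingredients have a history. Lowering the degree of a polynomial, or the size of a pencil, by testing its derivative against a kernel and a cokernel is the method of \cite{CS,MSW,MSY,BM}. The link between rationality and commutators of finite rank goes back to Connes and Duchamp--Reutenauer \cite{DR}. The use of commutators to restrict singular spectrum is classical \cite{Put}.

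\medskip\noindent
\textbf{\underline{Outline and Main Results:}}
Section \ref{sec:prelim} states the results that we quote. In Section \ref{sec:L2} we construct square integrable realizations (Theorem \ref{thm:L2}). In Section \ref{sec:crit} we show that a pencil has finitely many critical values (Lemma \ref{lem:Sard}) and relate them to the singular spectrum (Theorem \ref{thm:crit}). Section \ref{sec:Fisher} contains the solution of the first problem.

\begin{introthm}[Theorems \ref{thm:Holder} and \ref{thm:Fisher}]
Suppose that $\uX$ has finite free Fisher information. For every non-constant self-adjoint nc rational function $\fR$, the distribution of $\fR(\uX)$ is absolutely continuous and has a H\"older continuous distribution function. If $\fR$ is a polynomial of degree $m$, then the H\"older exponent can be taken to be $\frac2{3m}$, and the density is locally in $L^3$ outside a finite set which depends only on $\fR$.
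\end{introthm}

In Section \ref{sec:free} we turn to freely independent variables. There the critical values come in continuous families, and a further argument is needed.

\begin{introthm}[Theorems \ref{thm:free1} and \ref{thm:free2}]
Let $X_1,\ldots,X_d$ be bounded, self-adjoint and freely independent, and let $P$ be a self-adjoint nc polynomial.
\begin{enumerate}
\item If the distribution of $P(\uX)$ has a singular continuous part, then it equals the distribution of $h(X_j)$ for some $j$ and some real polynomial $h$. If in addition every $X_k$ has infinite spectrum, then $P=h(x_j)$.
\item If no $X_k$ has atoms and $P$ involves at least two variables, then the distribution of $P(\uX)$ is absolutely continuous.
\item If every $X_k$ has an absolutely continuous distribution, then so does every non-constant self-adjoint nc rational function in $\uX$.
\end{enumerate}
\end{introthm}

\section{Preliminaries}\label{sec:prelim}
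\noindent\textbf{Notations:}
$\cM$ is a von Neumann algebra with a faithful normal tracial state $\tau$, generated by the self-adjoint elements $X_1,\ldots,X_d$. We write $\cA$ for the $*$-algebra of affiliated operators, so that $\cM\subseteq L^2\subseteq L^1\subseteq\cA$. The operator norm is $\|\cdot\|$. The pairing $\la y,y'\ra=\tau(y'^*y)$ and the norm $\|\cdot\|_2$ are extended to matrices by summing over the entries. Linear maps, including $\tau$, act on matrices entrywise. The trace of a projection $p\in\cM^{N\times N}$ means $\Tr\tau(p)$, and $\rk T$ is the trace of the range projection of $T$.

A self-adjoint $S\in\cA^{n\times n}$ has the \textbf{distribution} $\mu_S(B)=\frac1n\Tr\tau(1_B(S))$, and we put $\mu_j=\mu_{X_j}$. The singular and the singular continuous parts of a measure $\mu$ are $\mu^{s}$ and $\mu^{sc}$. In estimates, $C$ and $\gamma$ are positive constants which may change from line to line.

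\subsection{NC rational functions \& realizations}
The nc rational functions in $x_1,\ldots,x_d$ over $\CC$ form the free skew field \cite{Co}. We give it the involution which fixes every $x_j$. A \textbf{pencil} is a matrix $\Lambda=A_0+\sum_jA_jx_j$ with complex coefficients. A square pencil is \textbf{full} if it is invertible over the free skew field, or equivalently, if it is invertible at some tuple of matrices. Thus fullness is an open condition on the coefficients.

By \cite[Corollary 4.8]{PV}, see also \cite{CR}, every nc rational function has realizations of each of the forms
\begin{align}
\fR&=d_0+c\,\Lambda^{-1}b,\quad b\text{ a column pencil},\ d_0\in\CC,\label{eq:FM}\\
\fR&=c\,\Lambda^{-1}b,\quad b\text{ a constant column},\label{eq:desc}
\end{align}
with $\Lambda$ full and $c$ a constant row. The size of a realization is the size of $\Lambda$. A polynomial has a realization \eqref{eq:desc} in which $\Lambda$ is unitriangular, so that $\Lambda^{-1}$ is polynomial. Controllability and observability take the following form.

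\begin{lemma}[\cite{CR}]\label{lem:min}
If $\fR\ne0$ and \eqref{eq:desc} has minimal size, then the entries of $\Lambda^{-1}b$ are linearly independent over $\CC$, and so are those of $c\Lambda^{-1}$.
\end{lemma}
\begin{proof}
Let $N$ be the size. A linear dependence gives $\Lambda^{-1}b=\Gamma V'$ with $\Gamma\in\CC^{N\times(N-1)}$ injective. Deleting a suitable row of $\Lambda\Gamma V'=b$ leaves $\Lambda'V'=b'$ with $\Lambda'$ full, and $\fR=c\Gamma\Lambda'^{-1}b'$ is a smaller realization. The argument for the row is symmetric.
\end{proof}

\subsection{Evaluations on operators}
The difference-differential operator $\partial_j$ is defined on words by $\partial_jw=\sum_{w=ux_ju'}u\otimes u'$. We always assume one of the following two hypotheses.
\begin{itemize}
\item[$(\Phi)$] $\uX$ has \textbf{finite free Fisher information}: there are self-adjoint $\xi_j\in L^2$ with $\tau(\xi_jQ(\uX))=(\tau\otimes\tau)((\partial_jQ)(\uX))$ for all $j$ and all nc polynomials $Q$.
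\item[(F)] $X_1,\ldots,X_d$ are \textbf{freely independent}.
\end{itemize}

\begin{theorem}[\cite{MSY}]\label{thm:MSY}
Assume $(\Phi)$, or assume \textup{(F)} and that no $\mu_j$ has atoms. Then the evaluation at $\uX$ extends to an embedding of the free skew field into $\cA$.
\end{theorem}

Indeed, this is proved in \cite{MSY} for tuples of maximal free entropy dimension, which covers both cases. The next result is used only in Theorem \ref{thm:free2}.

\begin{theorem}[\cite{ACSY}]\label{thm:ACSY}
Assume \textup{(F)}. Let $\uY$ be a self-adjoint tuple in a tracial von Neumann algebra such that $\mu_{Y_k}(\{\beta\})\ge\mu_k(\{\beta\})$ for all $k$ and all $\beta\in\RR$. Then $\rk T(\uY)\le\rk T(\uX)$ for every square matrix $T$ of nc polynomials.
\end{theorem}

\subsection{Dual operators}
Under (F), let $\cC_k$ be the unital $C^*$-algebra generated by $X_k$. A \textbf{reduced word} is a product $a_1\cdots a_r$, $r\ge1$, with $a_i\in\cC_{k_i}$, $\tau(a_i)=0$ and $k_i\ne k_{i+1}$; we call $k_i$ the type of the letter $a_i$. Reduced words are orthogonal to $1$, and together with $1$ they span a dense subspace of $L^2$. Reduced words with different sequences of types are orthogonal.

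\begin{lemma}\label{lem:dual}
There are $\kappa>0$ and linear maps $D_j:L^2\to L^1$ and $D_j^\dagger:\cM\to L^2$ such that, for all $y\in L^2$ and $y'\in\cM$,
\begin{equation}\label{eq:bounds}
\|D_jy'\|_2\le\kappa\|y'\|,\quad \|D_j^\dagger y'\|_2\le\kappa\|y'\|,\quad \la D_jy,y'\ra=\la y,D_j^\dagger y'\ra .
\end{equation}
The map $D_j$ commutes with the left multiplication by $X_k$ for $k\ne j$, while
\begin{equation}\label{eq:comm}
[D_j,X_j]y=\begin{cases}\tau(y)1&\text{under }(\Phi),\\ \tau(y)X_j-\tau(X_jy)1&\text{under \textup{(F)}}.\end{cases}
\end{equation}
In particular, $|\la D_jy,y'\ra|\le\kappa\|y\|_2\|y'\|$.
\end{lemma}
\begin{proof}
Assume $(\Phi)$. For $y=Q(\uX)$ put $D_jy=(\mathrm{id}\otimes\tau)((\partial_jQ)(\uX))$ and $D_j^\dagger y=y\xi_j-D_jy$. Dabrowski's inequalities (\cite{Dab}, see also \cite{MSW}) state that
\[
\|D_j^\dagger y\|_2\le\|\xi_j\|_2\|y\|,\qquad\|D_jy\|_2\le2\|\xi_j\|_2\|y\|.
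\]
The Leibniz rule gives \eqref{eq:comm} and the last identity in \eqref{eq:bounds} on polynomials. By that identity and Kaplansky's density theorem, both maps extend to bounded maps $L^2\to L^1$. Every $y'\in\cM$ is an $L^2$-limit of polynomials of norm at most $\|y'\|$. Hence the two inequalities persist by weak compactness in $L^2$, and the identities persist by continuity.

Assume (F). Let $D_j=D_j^\dagger$ be the orthogonal projection onto the closed span of the reduced words whose last letter has type $j$. This space is invariant under $X_k$ for $k\ne j$, and its sum with $\CC1$ is invariant under $X_j$. So $D_j+\tau(\cdot)1$ commutes with $X_j$, which is \eqref{eq:comm}.
\end{proof}

\section{Square Integrable Realizations}\label{sec:L2}
Even when $\fR(\uX)$ is bounded, the resolvent $\Lambda(\uX)^{-1}$ is a priori only an affiliated operator. Following the idea of \cite{PV}, we control the state vectors by recovering them from the derivatives of the function.

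\begin{theorem}\label{thm:L2}
Let $\uX$ be as in Theorem \ref{thm:MSY}, and let \eqref{eq:desc} be a realization of minimal size of $\fR\ne0$. If $S=\fR(\uX)$ is bounded, then the entries of $V=\Lambda(\uX)^{-1}b$ and of $U=c\Lambda(\uX)^{-1}$ belong to $L^2$.
\end{theorem}
\begin{proof}
Choose projections $f_k\uparrow1$ and $f_k'\uparrow1$ in $\cM$ such that $Vf_k$ and $f_k'U$ are bounded. Below, $y$ and $y'$ range over the elements of $\cM$ for which $Vy$ and $y'U$ are bounded. Fix $j\ge1$ and put $w=A_jV$. We make two observations.

(a) The functionals $\tau(y'\,\cdot)$ separate the points of the span of the $U_a$ and the $U_aX_j$. To see this, let $y'$ range over $\cM f_k'$.

(b) If $z$ lies in the span of the $V_a$ and the $X_jV_a$, and $|\tau(zy)|\le C\|y\|_2$ for all $y$, then $z\in L^2$. Indeed, $y=(zf_k)^*$ gives $\|zf_k\|_2\le C$ for all $k$.

Since $S=Ub=cV$, $b=\Lambda(\uX)V$ and $c=U\Lambda(\uX)$, we have
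\begin{equation}\label{eq:recover}
\tau(y'SD_jy)-\tau(y'D_j(Sy))=\tau\big(y'U\,[D_j,\Lambda(\uX)](Vy)\big).
\end{equation}
The left side has modulus at most $2\kappa\|y'\|\|S\|\|y\|_2$.

Under $(\Phi)$, the right side of \eqref{eq:recover} is $\sum_a\tau(y'U_a)\tau(w_ay)$. By (b), $\sum_a\tau(y'U_a)w_a\in L^2$ for every $y'$. By (a), the tensor
\[
\theta=\sum_aU_a\otimes[w_a]\in\cA\otimes_\CC(\cA/L^2)
\]
is zero. Under (F), the same reasoning gives $\sum_aU_aX_j\otimes[w_a]=\sum_aU_a\otimes[X_jw_a]$. Consider the finite dimensional space of all $(\mathrm{id}\otimes\varphi)\theta$, with $\varphi$ a linear functional on $\cA/L^2$. By the last identity it is invariant under the right multiplication by $X_j$. That multiplication has no eigenvectors, as $\mu_j$ has no atoms. So $\theta=0$ in this case too.

The $U_a$ are linearly independent by Lemma \ref{lem:min} and Theorem \ref{thm:MSY}. Hence $A_jV$ has entries in $L^2$ for all $j\ge1$, and then so does $A_0V=b-\sum_jX_jA_jV$. As $\Lambda$ is full, $\bigcap_{j=0}^d\ker A_j=\{0\}$, and therefore $V$ has entries in $L^2$. For $U$, apply this to $\fR^*=b^*(\Lambda^*)^{-1}c^*$.
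\end{proof}

It is convenient to rewrite a realization as a Hermitian eigenvalue problem.

\begin{definition}\label{def:L2}
Let $S\in\cM^{n\times n}$ be self-adjoint. A \textbf{square integrable realization} of $S$ consists of an $N\times N$ pencil $\cL=A_0+\sum_jA_jx_j$ with Hermitian coefficients and a matrix $W\in(L^2)^{N\times n}$, whose last $n$ rows form $I_n$, such that
\begin{equation}\label{eq:real}
\cL(\uX)W=EWS,\quad\text{where }E=0_{N-n}\oplus I_n .
\end{equation}
\end{definition}

\begin{cor}\label{cor:L2}
Let $\fr$ be a self-adjoint $n\times n$ matrix of nc rational functions. Suppose that $\fr$ is polynomial, or that $\uX$ is as in Theorem \ref{thm:MSY} and $\fr(\uX)$ is bounded. Then $S=\fr(\uX)$ has a square integrable realization whose pencil depends only on $\fr$. In the polynomial case, the entries of $W$ can be taken to be polynomials in $\uX$.
\end{cor}
\begin{proof}
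Take a unitriangular, respectively a minimal, realization of each non-zero entry, and form their direct sum. This gives $\fr=c\Lambda^{-1}b$ with constant matrices $b,c$, where $V=\Lambda(\uX)^{-1}b$ and $U=c\Lambda(\uX)^{-1}$ are polynomial, respectively square integrable. Now \eqref{eq:real} holds with
\[
\cL=\frac12\begin{bmatrix}0&-\Lambda^*&c^*\\-\Lambda&0&b\\c&b^*&0\end{bmatrix},\qquad W=\begin{bmatrix}V\\U^*\\I_n\end{bmatrix}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:bounded}
If $S=\fr(\uX)$ is unbounded, we use the bounded rational function $S'=(I_n+S^2)^{-1}$ instead. The map $t\mapsto(1+t^2)^{-1}$ is finite-to-one and sends Lebesgue null sets to null sets. So if $\mu_{S'}^s$ is carried by a finite, respectively countable, set, then so is $\mu_S^s$.
\end{remark}

\section{Critical Values of a Pencil}\label{sec:crit}
Throughout this section, $S,\cL,E$ and $W$ are as in Definition \ref{def:L2}.

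\subsection{Finiteness of the set of critical values}
For a column $v=(v_1,\ldots,v_N)^T$ of vectors in a Hilbert space, define the self-adjoint operators of finite rank
\[
K_j(v)=\sum_{a,b=1}^N(A_j)_{ab}\la\,\cdot\,,v_a\ra v_b,\qquad1\le j\le d.
\]
They satisfy $\la(A_j\otimes H)v,v\ra=\Tr(HK_j(v))$ for every bounded $H$, so they form the gradient of $\uY\mapsto\la\cL(\uY)v,v\ra$.

\begin{definition}
Let $\Theta=(\Theta_1,\ldots,\Theta_d)$ be a tuple of finite subsets of $\RR$, and put $p_j(x)=\prod_{\beta\in\Theta_j}(x-\beta)$. A number $t\in\RR$ is \textbf{$\Theta$-critical} if, on some Hilbert space, there are a bounded self-adjoint tuple $\uY$ and a column $v$ such that for all $j$,
\begin{equation}\label{eq:crit}
\cL(\uY)v=tEv,\quad\la Ev,v\ra=1,\quad[Y_j,K_j(v)]=0,\quad p_j(Y_j)K_j(v)=0.
\end{equation}
If all the $\Theta_j$ are empty, so that all $K_j(v)=0$, we simply call $t$ \textbf{critical}.
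\end{definition}

\begin{lemma}\label{lem:Sard}
The Hilbert space in \eqref{eq:crit} can be taken to be $\CC^{N(d+1)}$. For every $\Theta$, the set of $\Theta$-critical numbers is finite.
\end{lemma}
\begin{proof}
Compress $\uY$ to the span of all the vectors $v_a$ and $Y_jv_a$. This does not change $Y_jv_a$. The range of $K_j(v)$ lies in the span of the $v_a$ and is invariant under $Y_j$, so \eqref{eq:crit} is preserved. Adding a zero summand gives the first claim.

The $\Theta$-critical numbers therefore form a semialgebraic set. Suppose that it is infinite, so that it contains an interval. By semialgebraic selection and cell decomposition \cite{BCR}, on a smaller interval there is a $C^1$ solution $t\mapsto(\uY(t),v(t))$ of \eqref{eq:crit} along which each $K_j=K_j(v(t))$ has constant rank. Differentiating $t=\la\cL(\uY)v,v\ra$ gives
\begin{equation}\label{eq:one}
1=\sum_j\Tr(\dot Y_jK_j)+t\frac{d}{dt}\la Ev,v\ra=\sum_j\Tr(\dot Y_jK_j).
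\end{equation}
We show that each summand vanishes. Fix $j$ and drop it from the notation. If $p=1$, then $K=0$. Otherwise $p$ has simple roots, so $gp'\equiv1$ modulo $p$ for some polynomial $g$. Differentiate $p(Y)K=0$, multiply by $g(Y)$ and take the trace. As $K$ commutes with $Y$, we get
\[
\Tr(\dot YK)+\Tr\big(g(Y)p(Y)\dot K\big)=0.
\]
The range projection $\Pi$ of $K$ is $C^1$, and $\dot K=\dot K\Pi+K\dot\Pi$. Since $\Pi p(Y)=0$ and $p(Y)K=0$, the second trace is zero. Thus $\Tr(\dot YK)=0$, which contradicts \eqref{eq:one}.
\end{proof}

\subsection{Generalized eigenvectors}
Let $\cH=(L^2)^{1\times n}$, and regard $W$ as the column $v$ of its rows $v_1,\ldots,v_N\in\cH$. Put $e_B=1_B(S)$ and $\mu=n\mu_S$. The right multiplication by $S$ is self-adjoint on $\cH$ and commutes with the left action of $\cM$. Diagonalizing it, we obtain a direct integral \cite[Chapter IV]{Tak}
\[
\cH=\int^\oplus\cH_t\,d\mu(t),\quad X_j=\int^\oplus X_j(t)\,d\mu(t),\quad v_a=\int^\oplus v_a(t)\,d\mu(t).
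\]
For $\mu$-almost every $t$, the tuple $\uX(t)$ defines a representation of the unital $C^*$-algebra $C^*(\uX)\subseteq\cM$. By \eqref{eq:real} and the equality $\|EWe_B\|_2^2=\mu(B)$, we also have
\begin{equation}\label{eq:fibre}
\cL(\uX(t))v(t)=tEv(t),\qquad\la Ev(t),v(t)\ra=1
\end{equation}
almost everywhere. The last $n$ of the $v_a$ form a cyclic set for $C^*(\uX)$ in $\cH$, so the last $n$ of the $v_a(t)$ form a cyclic set in $\cH_t$ for almost every $t$.

To treat both hypotheses at once, write
\[
T_j(v)=K_j(v)\ \text{ under }(\Phi),\qquad T_j(v)=[K_j(v),X_j]\ \text{ under (F)},
\]
with $X_j(t)$ in place of $X_j$ for columns over $\cH_t$.

\begin{lemma}\label{lem:est}
Let $y,y'\in\cM^{1\times n}$. For every finite family of disjoint bounded intervals $I$ of positive lengths $|I|$, there are numbers $\rho_I\ge0$ such that
\[
|\la T_j(ve_I)y',y\ra|\le|I|\,\|We_I\|_2\,\rho_I\quad\text{and}\quad\sum_I\rho_I^2\le C,
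\]
where $C$ does not depend on the family.
\end{lemma}
\begin{proof}
Choose $s_I\in I$, and put $\cL_I=\cL(\uX)-s_IE$ and $g_I=(S-s_I)e_I/|I|$. Consider the columns $z=We_Iy^*$ and $z'=We_Iy'^*$ over $L^2$. We have $\tau(z_b)=\la v_be_I,y\ra$ and $\tau(X_jz_b)=\la v_be_I,X_jy\ra$, and similarly for $z'$. Hence \eqref{eq:comm} gives
\[
\la T_j(ve_I)y',y\ra=\la[D_j,\cL_I]z,z'\ra .
\]
By \eqref{eq:real}, $\cL_Iz=|I|\,EWg_Iy^*$ and $\cL_Iz'=|I|\,EWg_Iy'^*$. These columns are bounded, since $EW$ is a constant isometry. Thus $D_j\cL_Iz$ is square integrable, and so is $\cL_ID_jz$. Using $z'^*(\cL_ID_jz)=(\cL_Iz')^*D_jz$ in $\cA$, and then \eqref{eq:bounds}, we get
\[
\la[D_j,\cL_I]z,z'\ra=\la D_j\cL_Iz,z'\ra-\la z,D_j^\dagger\cL_Iz'\ra .
\]
The first inequality follows, with
\[
\rho_I=\|y'\|\,\|D_j(g_Iy^*)\|_2+\|y\|\,\|D_j^\dagger(g_Iy'^*)\|_2 .
\]
The sum $\sum_I\|D_j(g_Iy^*)\|_2^2$ is the average of $\|D_j(\sum_I\pm g_Iy^*)\|_2^2$ over all choices of signs. Since $\|\sum_I\pm g_I\|\le1$, it is at most $n\kappa^2\|y\|^2$. The terms with $D_j^\dagger$ are treated in the same way.
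\end{proof}

\begin{theorem}\label{thm:crit}
For $\mu^s$-almost every $t$ and all $j$, we have $K_j(v(t))=0$ under $(\Phi)$, and $[K_j(v(t)),X_j(t)]=0$ under \textup{(F)}.
\end{theorem}
\begin{proof}
Fix $y,y'\in\cM^{1\times n}$. Let $I_m(t)$ be the dyadic interval of length $2^{-m}$ which contains $t$, and put
\[
k_m(t)=\mu(I_m(t))^{-2}\la T_j(ve_{I_m(t)})y',y\ra .
\]
This is a fixed linear combination of products of two $\mu$-averages over $I_m(t)$. The averaged functions, such as $\la v_b(\cdot),y(\cdot)\ra$, are $\mu$-integrable. By martingale convergence, $k_m(t)$ tends to
\[
k(t)=\la T_j(v(t))y'(t),y(t)\ra
\]
for $\mu$-almost every $t$. As $\sum_I\|We_I\|_2^2\le\|W\|_2^2$, Lemma \ref{lem:est} and the Cauchy--Schwarz inequality give
\[
\int\frac{\mu(I_m(t))}{|I_m(t)|}\,|k_m(t)|\,d\mu(t)=\sum_I\frac{|\la T_j(ve_I)y',y\ra|}{|I|}\le C
\]
for all $m$. For $\mu^s$-almost every $t$, the ratio $\mu(I_m(t))/|I_m(t)|$ tends to infinity. By Fatou's lemma, $k=0$ $\mu^s$-almost everywhere. Finally, let $y,y'$ run through a countable subset of $\cM^{1\times n}$ which is dense in $\cH$. Its values at $t$ span a dense subspace of $\cH_t$ for almost every $t$, so $T_j(v(t))=0$.
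\end{proof}

\section{Finite Free Fisher Information}\label{sec:Fisher}
In this section we assume $(\Phi)$. We first estimate the mass of short intervals, and then combine this with Section \ref{sec:crit}.

\subsection{Lower bounds for polynomials and pencils}
We use two elementary facts about a matrix $T$ over $\cM$ and a projection $p$ of trace at least $s>0$.
\begin{enumerate}
\item[(i)] If $T$ is square and $\|Tp\|\le\eps$, then $q=1_{[0,\eps]}(|T^*|)$ has trace at least $s$, and $\|qT\|\le\eps$. This holds because $p\wedge1_{(\eps,\infty)}(|T|)=0$, and $|T|$ and $|T^*|$ have the same distribution.
\item[(ii)] There is a projection $p'\le p$ of trace at least $s/2$ with $\|Tp'\|\le(2/s)^{1/2}\|Tp\|_2$. This is Chebyshev's inequality for $pT^*Tp$.
\end{enumerate}

\begin{proposition}\label{prop:poly}
For every $m\ge0$ there is $\gamma_m>0$ with the following property. Let $Q$ be a nc polynomial of degree $m$ in which some word of length $m$ has coefficient $1$. Then $\|Q(\uX)p\|\ge\gamma_ms^{3m/2}$ for every projection $p\in\cM$ of trace at least $s>0$.
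\end{proposition}
The constant does not depend on the remaining coefficients of $Q$. This lets us choose the lower order terms freely in the induction.
\begin{proof}
Take $\gamma_0=1$. Let $m\ge1$, let $x_jw$ be the given word, and put $\eps=\|Q(\uX)p\|$. Write $\partial_jQ=\sum_uu\otimes Q_u$, where $u$ runs over the words, so that $\deg Q_u\le m-1-|u|$. Add to $Q_\emptyset$ a polynomial of degree at most $m-2$ to obtain $R$ such that $R(\uX)p$ is orthogonal to $R'(\uX)p$ whenever $\deg R'\le m-2$. Then $R$ has degree $m-1$, and $w$ has coefficient $1$ in $R$. For $y=pR(\uX)^*$ we get
\[
[D_j,Q(\uX)]y=\sum_uu(\uX)\,\tau(Q_u(\uX)y)=\|y\|_2^2\,1 .
\]
Let $q$ be given by (i) for $T=Q(\uX)$. Then
\[
s\|y\|_2^2\le|\la D_j(Q(\uX)y),q\ra|+|\la D_jy,Q(\uX)^*q\ra|\le2\kappa\eps\|y\|_2 ,
\]
so $\|R(\uX)p\|_2\le2\kappa\eps/s$. By (ii) and the induction hypothesis,
\[
\gamma_{m-1}(s/2)^{3(m-1)/2}\le\|R(\uX)p'\|\le2^{3/2}\kappa\,\eps\,s^{-3/2}.\qedhere
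\]
\end{proof}

For pencils, the induction is on the size, and it uses the following step.

\begin{lemma}\label{lem:red}
Let $\cK$ be a compact set of full pencils of size $N\ge2$. There are a compact set $\cK'$ of full pencils of size $N-1$ and a constant $C$ with the following property. Suppose that $\Lambda\in\cK$, that $p\in\cM^{N\times N}$ is a projection, and that $b\in\CC^N$ is a unit vector with $\|b^*p\|\le1/2$. Then there are $\Lambda'\in\cK'$ and a projection $\tilde p$ with the same trace as $p$, such that
\[
\|\Lambda'(\uX)\tilde p\|\le C\big(\|\Lambda(\uX)p\|+\|b^*p\|\big).
\]
\end{lemma}
\begin{proof}
For $\Lambda\in\cK$ and an isometry $\Gamma\in\CC^{N\times(N-1)}$, some row of $\Lambda\Gamma$ can be deleted so as to leave a full pencil $\Lambda'$. The same row works on a compact neighbourhood of $(\Lambda,\Gamma)$, and a finite cover gives $\cK'$.

Choose $\Gamma$ with $\Gamma\Gamma^*=I_N-bb^*$, and let $\tilde p$ be the range projection of $\Gamma^*p$. Every $\zeta$ in the range of $p$ satisfies $\|\Gamma^*\zeta\|\ge\|\zeta\|/2$, so $\tilde p$ and $p$ have the same trace. The estimate follows from $\Lambda(\uX)\Gamma(\Gamma^*\zeta)=\Lambda(\uX)\zeta-\Lambda(\uX)bb^*\zeta$.
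\end{proof}

\begin{proposition}\label{prop:pencil}
Let $\cK$ be a compact set of full pencils of size $N$. There is $\gamma>0$ such that $\|\Lambda(\uX)p\|\ge\gamma s^{3N/2}$ for all $\Lambda\in\cK$ and all projections $p\in\cM^{N\times N}$ of trace at least $s>0$.
\end{proposition}
\begin{proof}
Let $\Lambda=A_0+\sum_jA_jx_j$ and $\eps=\|\Lambda(\uX)p\|$, and let $q$ be given by (i). Put $X_0=1$, and consider the Hermitian matrices $G=\tau(p)$ and $H_k=\tau(qX_k)$, $0\le k\le d$. For $a,b\in\CC^N$, let $z=pb$ and $z'=qaX_k$. For $j\ge1$,
\[
|\la A_jGb,H_ka\ra|=|\la D_j\Lambda(\uX)z,z'\ra-\la D_jz,\Lambda(\uX)^*z'\ra|\le C\eps\|z\|_2\|a\| .
\]
As $\|z\|_2=\|G^{1/2}b\|$, this says that $\|H_kA_jG^{1/2}\|\le C\eps$. Moreover, $\sum_{k=0}^dH_kA_k=\tau(q\Lambda(\uX))$ has norm at most $\eps$. Therefore
\[
\|H_0A_jG^{1/2}\|\le C\eps,\qquad0\le j\le d.
\]
The matrix $H_0$ has a unit eigenvector $a$ with eigenvalue at least $s/N$. By fullness and compactness, $\max_{0\le j\le d}\|A_j^*a\|$ is bounded below. So the least eigenvalue of $G^{1/2}$ is at most $C\eps/s$, and a corresponding unit eigenvector $b$ satisfies $\|b^*p\|_2\le C\eps/s$. By (ii), there is $p'\le p$ of trace at least $s/2$ with
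\[
\|b^*p'\|\le C\eps s^{-3/2}.
\]
If $\|b^*p'\|>1/2$, which is always the case for $N=1$, then $\eps\ge\gamma s^{3/2}$, and we are done because $s\le N$. Otherwise, Lemma \ref{lem:red} and induction on $N$ give $\gamma s^{3(N-1)/2}\le C\eps s^{-3/2}$.
\end{proof}

\subsection{Conclusions and main results}
\begin{theorem}\label{thm:Holder}
Let $\fR$ be a non-constant self-adjoint nc rational function. Suppose that $\fR$ is a polynomial of degree $m$, or that it has a realization \eqref{eq:FM} of size $m$. Then there is $C$ such that $\mu_{\fR(\uX)}(I)\le C|I|^{2/(3m)}$ for every interval $I$.
\end{theorem}
\begin{proof}
Let $S=\fR(\uX)$ and $e=1_{[t-\eps,t+\eps]}(S)$, so that $\|(S-t)e\|\le\eps$. For a polynomial, divide $\fR-t$ by a non-zero coefficient of degree $m$ and apply Proposition \ref{prop:poly}.

In the second case $c\ne0$. Put $\nu_t=\|(c,d_0-t)\|\ge\|c\|$ and
\[
\Lambda_t=\begin{bmatrix}\Lambda&-b\\c/\nu_t&(d_0-t)/\nu_t\end{bmatrix}.
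\]
These pencils are full since $\fR\ne t$. Their limits as $t\to\pm\infty$ are full too, so they lie in a compact set of full pencils. Let $z$ be the column with blocks $\Lambda(\uX)^{-1}b(\uX)e$ and $e$, and let $p$ be its range projection, which has trace $\tau(e)$. The only non-zero entry of $\Lambda_t(\uX)z$ is $(S-t)e/\nu_t$, and $z^*z\ge e$. Hence $\|\Lambda_t(\uX)p\|\le\eps/\|c\|$.

The last row of $\Lambda_t$ is a constant unit vector. So for $\eps\le\|c\|/2$, Lemma \ref{lem:red} reduces the size to $m$, and Proposition \ref{prop:pencil} gives $\gamma\tau(e)^{3m/2}\le C\eps$. For larger $\eps$ the claim is trivial.
\end{proof}

\begin{theorem}\label{thm:Fisher}
For every self-adjoint $n\times n$ matrix $\fr$ of nc rational functions there is a finite set $\Sigma\subset\RR$ such that the following holds whenever $\uX$ has finite free Fisher information.
\begin{enumerate}
\item The singular part of $\mu_{\fr(\uX)}$ is carried by $\Sigma$.
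\item If $n=1$ and $\fr$ is not constant, then $\mu_{\fr(\uX)}$ is absolutely continuous.
\item If $\fr$ is polynomial, then $\mu_{\fr(\uX)}$ has a density in $L^3_{loc}(\RR\setminus\Sigma)$.
\end{enumerate}
\end{theorem}
\begin{proof}
1. By Remark \ref{rem:bounded} and Corollary \ref{cor:L2}, we may assume that $S=\fr(\uX)$ has a square integrable realization whose pencil depends only on $\fr$. Let $\Sigma$ be the set of its critical numbers, which is finite by Lemma \ref{lem:Sard}. By \eqref{eq:fibre} and Theorem \ref{thm:crit}, $\mu^s$-almost every $t$ lies in $\Sigma$.

2. By part 1 the singular part is atomic, and by Theorem \ref{thm:Holder} there are no atoms.

3. Now $W$ is bounded. Let $J$ be a compact interval disjoint from $\Sigma$. For an interval $I\subseteq J$ with $\mu(I)>0$, put $v^I=\mu(I)^{-1/2}ve_I$. These columns are uniformly bounded in $\cH^N$, and
\[
\la Ev^I,v^I\ra=1,\qquad\|(\cL(\uX)-tE)v^I\|_2\le|I|\quad(t\in I).
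\]
We claim that $\max_j\Tr K_j(v^I)^2\ge\gamma$ for all sufficiently short $I$. If not, take a sequence of intervals along which both $|I|$ and this maximum tend to zero. Compress to $\CC^{N(d+1)}$ as in Lemma \ref{lem:Sard}, and pass to a convergent subsequence. The limit yields a critical number in $J$, which is impossible.

On the other hand,
\[
\Tr K_j(v^I)^2=\mu(I)^{-2}\sum_{a,b}(A_j)_{ab}\la K_j(ve_I)v_b,v_a\ra .
\]
Apply Lemma \ref{lem:est} to the bounded rows $v_a,v_b$, and use $\|We_I\|_2\le\|W\|\mu(I)^{1/2}$. For every sufficiently fine partition of $J$, we obtain $\mu(I)^{3/2}\le|I|\rho_I$ with $\sum_I\rho_I^2\le C$, that is,
\[
\sum_I|I|\Big(\frac{\mu(I)}{|I|}\Big)^3\le C .
\]
So the step functions with values $\mu(I)/|I|$ are bounded in $L^3(J)$. A weak limit of them, as the mesh tends to zero, is a density of $\mu$ on $J$.
\end{proof}

\begin{example}
The exponents are optimal already for $d=1$. A variable with a compactly supported density in $L^3$ has finite free Fisher information \cite{Voi}. Taking $\fr=x_1$, we see that $L^3$ cannot be replaced by any $L^p$ with $p>3$. Next, let $X_1$ have a density proportional to $t^{\delta-1/3}$ on $[0,1]$, where $\delta>0$. Then $\mu_{X_1^m}([0,\eps])=\eps^{(2/3+\delta)/m}$ for $\eps\le1$. The polynomial $x_1^m$ has degree $m$ and a realization \eqref{eq:FM} of size $m$, so both cases of Theorem \ref{thm:Holder} are sharp.
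\end{example}

\section{Freely Independent Variables}\label{sec:free}
In this section we assume (F). Theorem \ref{thm:crit} now says only that the range of $K_j(v(t))$ is spanned by eigenvectors of $X_j(t)$. Their eigenvalues need not be atoms of $\mu_j$, and they may vary with $t$. We begin by describing such eigenvectors.

\subsection{Eigenvalues which are not atoms}
\begin{lemma}\label{lem:ind}
Let $\pi$ be a unital representation of $C^*(\uX)$, and let $\eta$ be a unit vector with $\pi(X_j)\eta=\alpha\eta$, where $\mu_j(\{\alpha\})=0$. Let $\cG$ be the cyclic subspace generated by $\eta$. There is an isometry $J:\cG\to L^2$ such that $J\eta=1$ and
\begin{equation}\label{eq:J}
X_kJ\zeta-J\pi(X_k)\zeta=\delta_{jk}\la\zeta,\eta\ra(X_j-\alpha),\qquad\zeta\in\cG,\ 1\le k\le d.
\end{equation}
Consequently, if $\beta$ is an eigenvalue of $\pi(X_k)$ on $\cG$ and $(k,\beta)\ne(j,\alpha)$, then $\beta$ is an atom of $\mu_k$.
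\end{lemma}
\begin{proof}
Let $\varphi=\la\pi(\cdot)\eta,\eta\ra$. Let $F$ be the projection of $L^2$ onto the closed span of the reduced words whose first letter has type $j$. If neither the first nor the last letter of a reduced word $w$ has type $j$, then $FwF=0$. For $f\in\cC_j$ with $0\le f\le1$, we have $(1-F)f^2(1-F)=\tau(f^2)(1-F)$. Therefore
\[
\|fwf\|\le\|f(1-F)wf\|+\|fFw(1-F)f\|\le2\|w\|\|f\|_2 .
\]
As $\alpha$ is not an atom, we can take $f(\alpha)=1$ with $\|f\|_2$ arbitrarily small. Since $\varphi(w)=\varphi(fwf)$, we get $\varphi(w)=0$. Letters of type $j$ act on $\eta$ as scalars, so $\varphi$ vanishes on every reduced word which has a letter of another type. Thus $\varphi(y)=(\mathbb E_jy)(\alpha)$, where $\mathbb E_j$ is the trace preserving conditional expectation of $C^*(\uX)$ onto $\cC_j$.

Let $\cW$ be the span of $1$ and of the reduced words whose last letter is not of type $j$. For $w,w'\in\cW$ and $a\in\cC_j$ with $\tau(a)=0$, we have $wa\perp w'$. So $\mathbb E_j(w'^*w)=\tau(w'^*w)$, and $J:\pi(w)\eta\mapsto w$ is isometric. Every reduced word lies in $\cW\cC_j$, so $\pi(\cW)\eta$ is dense in $\cG$.

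The space $\cW$ is invariant under $X_k$ for $k\ne j$, and $X_j$ maps the reduced words in $\cW$ into $\cW$. Hence \eqref{eq:J} has to be checked only for $k=j$ and $\zeta=\eta$, where it is clear. Finally, if $\pi(X_k)\zeta=\beta\zeta$ and $(k,\beta)\ne(j,\alpha)$, then the right side of \eqref{eq:J} is zero, so $X_kJ\zeta=\beta J\zeta$.
\end{proof}

\begin{proposition}\label{prop:eigen}
Suppose that $S$ has a square integrable realization, and use the notation of Section \ref{sec:crit}. For $\mu^{sc}$-almost every $t$ there are an index $j$ with $\mu_j^{sc}\ne0$, a number $\alpha$ which is not an atom of $\mu_j$, and a unit vector $\eta$ in the span of the $v_a(t)$, such that $X_j(t)\eta=\alpha\eta$.
\end{proposition}
\begin{proof}
Call $\Theta$ atomic if each $\Theta_k$ consists of atoms of $\mu_k$. There are countably many atomic tuples. For each of them and each $j$, consider the pairs $(\alpha,t)$ such that $\alpha\notin\Theta_j$ and $t$ is $(\Theta_1,\ldots,\Theta_j\cup\{\alpha\},\ldots,\Theta_d)$-critical. By Lemma \ref{lem:Sard}, these pairs form a semialgebraic set with finitely many points over each $\alpha$. So they lie in the zero set of a non-zero real polynomial $q_{\Theta,j}(\alpha,t)$. Outside a finite set of values of $t$, the real roots $\alpha$ of $q_{\Theta,j}$ are given by finitely many $C^1$ functions of $t$ on open intervals.

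Choose a Lebesgue null set $B$ which carries $\mu^{sc}$, and on which Theorem \ref{thm:crit} and the properties listed around \eqref{eq:fibre} hold. Removing a countable set, we may assume that $B$ avoids the finite sets just mentioned, and contains no $\Theta$-critical number with $\Theta$ atomic. Then all the real roots of the polynomials $q_{\Theta,j}(\cdot,t)$, $t\in B$, lie in one Lebesgue null Borel set $B'$.

Let $t\in B$. For every $k$, the range of $K_k(v(t))$ is spanned by eigenvectors of $X_k(t)$. Since $t$ is not $\Theta$-critical for an atomic $\Theta$, there are $j$ and a unit vector $\eta$ in the range of $K_j(v(t))$ with $X_j(t)\eta=\alpha\eta$, where $\alpha$ is not an atom of $\mu_j$.

Let $\Pi$ be the projection onto the cyclic subspace $\cG$ of $\eta$. It commutes with $\uX(t)$, so $\cL(\uX(t))\Pi v(t)=tE\Pi v(t)$. Moreover $E\Pi v(t)\ne0$, because the last $n$ of the $v_a(t)$ form a cyclic set. The operator $K_k(\Pi v(t))=\Pi K_k(v(t))\Pi$ commutes with $X_k(t)$ and has its range in $\cG$. By Lemma \ref{lem:ind}, the eigenvalues of $X_k(t)$ on this range are atoms of $\mu_k$, except possibly for $\alpha$ when $k=j$. Normalizing $\Pi v(t)$, we conclude that $q_{\Theta,j}(\alpha,t)=0$ for some atomic $\Theta$. Hence $\alpha$ belongs to the set $B_j'$ obtained from $B'$ by removing the atoms of $\mu_j$.

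If $\mu_j^{sc}=0$, then $1_{B_j'}(X_j)=0$, and so $1_{B_j'}(X_j(t))=0$ for almost every $t$. Such an index $j$ can therefore occur only for $t$ in a $\mu$-null set.
\end{proof}

\subsection{Conclusions and main results}
\begin{theorem}\label{thm:free1}
Let $X_1,\ldots,X_d$ be freely independent, with $\mu_j^{sc}=0$ for all $j$.
\begin{enumerate}
\item $\mu_{P(\uX)}^{sc}=0$ for every self-adjoint matrix $P$ of nc polynomials.
\item Suppose that all the $\mu_j$ are absolutely continuous. Then $\mu_{\fr(\uX)}^{sc}=0$ for every self-adjoint matrix $\fr$ of nc rational functions. If $\fr$ is scalar and not constant, then $\mu_{\fr(\uX)}$ is absolutely continuous.
\end{enumerate}
\end{theorem}
\begin{proof}
The singular continuous parts vanish by Corollary \ref{cor:L2}, Remark \ref{rem:bounded} and Proposition \ref{prop:eigen}. In the last assertion there are no atoms, since $\fr(\uX)-t$ is invertible in $\cA$ for every $t$ by Theorem \ref{thm:MSY}.
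\end{proof}

We finally remove all the assumptions on the distributions. The proof turns the eigenvector of Proposition \ref{prop:eigen} into a rational identity, and then compares the singularities of its two sides on matrices. We write $\sigma(\cdot)$ for the spectrum.

\begin{theorem}\label{thm:free2}
Let $X_1,\ldots,X_d$ be freely independent, and let $P$ be a self-adjoint nc polynomial with $\mu_{P(\uX)}^{sc}\ne0$. Then there are an index $j$ and a real polynomial $h$ with the following properties.
\begin{enumerate}
\item $P(\uY)$ is unitarily equivalent to $h(Y_j)$ for every tuple $\uY$ of Hermitian matrices such that $\sigma(Y_k)\subseteq\sigma(X_k)$ for all $k\ne j$.
\item $P(\uX)$ and $h(X_j)$ have the same distribution.
\item If $\sigma(X_k)$ is infinite for all $k\ne j$, then $P=h(x_j)$.
\end{enumerate}
Consequently, if no $\mu_k$ has atoms, then every self-adjoint nc polynomial which involves at least two variables has an absolutely continuous distribution at $\uX$.
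\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:eigen} to a realization of $S=P(\uX)$ with polynomial $W$. There are an index $j$ with $\mu_j^{sc}\ne0$ and an uncountable set $B$, containing no atom of $\mu_S$, such that each $t\in B$ comes with some $\alpha=\alpha_t$ and $\eta$ for this $j$. Since $v_N=1$, we may assume that for $t\in B$ we have $P(\uX(t))v_N(t)=tv_N(t)$ and $\eta=Q(\uX(t))v_N(t)$, for a polynomial $Q$ which depends on $t$.

\smallskip\noindent
\textbf{\underline{A rational identity:}}
Fix $t\in B$. Let $\cG$ and $J$ be as in Lemma \ref{lem:ind}, and let $\zeta$ be the projection of $v_N(t)$ onto $\cG$. Then $P(\uX(t))\zeta=t\zeta$ and $Q(\uX(t))\zeta=\eta$. By \eqref{eq:J} and induction on the degree, for every polynomial $R$ there is a polynomial $R'$ with $R(\uX)J\zeta-JR(\uX(t))\zeta=R'(\uX)(X_j-\alpha)$. Hence there are polynomials $a,b$ such that
\[
(P(\uX)-t)J\zeta=a(\uX)(X_j-\alpha),\qquad Q(\uX)J\zeta=1+b(\uX)(X_j-\alpha).
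\]
Both $P(\uX)-t$ and $X_j-\alpha$ are invertible in $\cA$. Eliminating $J\zeta$, we see that
\begin{equation}\label{eq:identity}
(x_j-\alpha)^{-1}=Q(P-t)^{-1}a-b
\end{equation}
holds at $\uX$. Consider the polynomial matrix
\[
M_t=\begin{bmatrix}P-t&0&a\\0&x_j-\alpha&1\\Q&-1&b\end{bmatrix}.
\]
At a tuple where the two inverses in \eqref{eq:identity} exist, the Schur complement formula shows that $\rk M_t\ge2$, with equality if and only if \eqref{eq:identity} holds there. In particular, $\rk M_t(\uX)=2$.

\smallskip\noindent
\textbf{\underline{Passing to matrices:}}
Let $\cY$ be the set of the tuples in (1), of all sizes. We use the normalized trace on matrices. Choose a countable dense subset $\cY_0\subseteq\cY$ such that, whenever $\mu_k$ is purely atomic, the eigenvalues of $Y_k$ are atoms of $\mu_k$ for all $\uY\in\cY_0$. This is possible because such an index $k$ differs from $j$, and the atoms are then dense in $\sigma(X_k)$.

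Let $\uY\in\cY_0$. Put $\lambda_k=\mu_{Y_k}$ if $\mu_k$ is purely atomic, and otherwise let $\lambda_k$ be the normalized continuous part of $\mu_k$. For small $\theta>0$, each $(\mu_k-\theta\lambda_k)/(1-\theta)$ is a probability measure. Fix a self-adjoint tuple $\uZ$ with these distributions. If the summands of $\uY\oplus\uZ$ are given the weights $\theta$ and $1-\theta$, then Theorem \ref{thm:ACSY} applies, and
\[
\theta\rk M_t(\uY)+(1-\theta)\rk M_t(\uZ)\le2 .
\]
Remove from $B$ the atoms of the countably many operators $P(\uZ)$ obtained in this way; $B$ remains uncountable. As $\alpha_t$ is not an atom of $Z_j$, we now have $\rk M_t(\uZ)\ge2$, and so $\rk M_t(\uY)\le2$. This is a closed condition on $\uY$, hence it holds for all $\uY\in\cY$ and all $t\in B$.

\smallskip\noindent
\textbf{\underline{Comparing singularities:}}
Suppose that $\uY\in\cY$, $t\in B$, and $P(\uY)-t$ is invertible. For small real $\eps\ne0$, the identity \eqref{eq:identity} holds at the tuple in which $Y_j$ is replaced by $Y_j+\eps$. Its right side stays bounded as $\eps\to0$, so $Y_j-\alpha_t$ is invertible. In other words,
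\begin{equation}\label{eq:impl}
\alpha_t\in\sigma(Y_j)\Longrightarrow t\in\sigma(P(\uY)),\qquad\uY\in\cY,\ t\in B.
\end{equation}
Choose $\beta_k\in\sigma(X_k)$ for $k\ne j$, and let $h(x_j)$ be obtained from $P$ by substituting $\beta_k$ for $x_k$. For matrices of size one, \eqref{eq:impl} gives $t=h(\alpha_t)$. Thus, if $Y_j=\operatorname{diag}(\alpha_1,\ldots,\alpha_r)$ with distinct entries from the infinite set $\{\alpha_t:t\in B\}$, then the $h(\alpha_i)$ are distinct eigenvalues of $P(\uY)$, and
\begin{equation}\label{eq:char}
\det(z-P(\uY))=\det(z-h(Y_j)).
\end{equation}
Both sides are polynomials in the $\alpha_i$, so \eqref{eq:char} holds for every real diagonal $Y_j$. By unitary conjugation it holds on all of $\cY$, which proves (1).

By asymptotic freeness \cite{VDN}, the joint moments of $\uX$ are limits of those of tuples in $\cY$. So (1) implies (2).

Suppose that $\sigma(X_k)$ is infinite for all $k\ne j$. For fixed eigenvectors, \eqref{eq:char} is a polynomial identity in the eigenvalues of the $Y_k$, so it extends to all Hermitian tuples. For fixed $Y_j$, the polynomial map $(Y_k)_{k\ne j}\mapsto P(\uY)$ is then bounded by $\|h(Y_j)\|$, and hence constant. Its value at $Y_k=\beta_kI$ is $h(Y_j)$. A nc polynomial is determined by its values on Hermitian matrices, so (3) follows.

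Finally, if no $\mu_k$ has atoms, then all the spectra $\sigma(X_k)$ are infinite. A polynomial which involves two variables then has no singular continuous part by (3), and no atoms by Theorem \ref{thm:MSY}.
\end{proof}

\begin{example}
Let $X_2$ have a singular continuous distribution. If $X_1$ is a symmetry, then $X_1X_2X_1$ has the same distribution as $X_2$. So the assumption on the spectra in Theorem \ref{thm:free2}(3) is needed. For any $X_1$, the self-adjoint rational function $ux_2u^{-1}$ with $u=(x_1-i)(x_1+i)^{-1}$ also has the distribution of $X_2$. So the last assertion of Theorem \ref{thm:free2} does not extend to rational functions.
\end{example}

\end{document}
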